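\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[centering,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{fcts}[thm]{Facts}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\Defn}[1]{\textbf{#1}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bt}{\hat{0}}
\newcommand{\tp}{\hat{1}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\VC}{VC}

\title[Resolving cycles in lattices]{Resolving cycles in lattices: from VC dimension two to spheres of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

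\begin{abstract}
We construct a concept class of VC dimension two and infinite spherical dimension, which answers a question of Chornomaz, Moran and Waknine. It follows that finite classes of VC dimension two cannot all be embedded in extremal classes of bounded VC dimension, and that their list replicability numbers are unbounded. The construction propagates resolutions of cycles, in the sense of higher chordality, through lattices of breadth two.
\end{abstract}

\maketitle

\section{Introduction}

The VC dimension is the basic measure of the complexity of a family of sets. It governs uniform convergence, $\varepsilon$-nets and PAC learning. Several recent lower bounds in learning theory, however, come from the Borsuk--Ulam theorem, and they use a shattered set only through the sphere that it spans. It is natural to ask whether a family can contain large spheres without shattering large sets. In this paper we show that it can.

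A \Defn{concept class} is a family $\CC$ of subsets of a set $X$. Its \Defn{VC dimension} $\VC(\CC)$ is the largest size of a set $S\subseteq X$ that is \Defn{shattered}, meaning that every subset of $S$ is a trace $C\cap S$ with $C\in\CC$. A \Defn{sample} is a finite subset $\sigma$ of $X\times\{+,-\}$. A concept \Defn{realizes} $\sigma$ if it contains all points that $\sigma$ labels $+$ and none that $\sigma$ labels $-$. Reversing all labels gives the sample $-\sigma$, and
\[
N(\CC):=\{\sigma:\ \text{each of $\sigma$ and $-\sigma$ is realized by some member of $\CC$}\}
\]
is a simplicial complex with a free involution. The \Defn{spherical dimension} $\sd(\CC)$, introduced by Chornomaz, Moran and Waknine \cite{CMW}, is the supremum of those $n$ for which there is a continuous map $f:S^n\to N(\CC)$ with $f(-x)=-f(x)$.

A shattered set of size $d$ spans the boundary of a cross-polytope in $N(\CC)$, so $\sd(\CC)\ge\VC(\CC)-1$. Shattered sets of the dual class give spheres as well. For this reason $\sd(\CC)$ can be exponential in $\VC(\CC)$, see \cite{CCMY,CMW}, and to our knowledge no superexponential gap was known. The main question of \cite{CMW} is whether finite VC dimension implies finite spherical dimension. It is shown there that this holds for extremal classes, and that the general question is equivalent to a form of the problem of Alon, Hanneke, Holzman and Moran \cite{AHHM} on disambiguating halfspaces with margin.

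The question also arises in the study of sign rank. There one asks whether the $\mathbb{Z}_2$-coindex of the sign complex of a total sign matrix is bounded by a function of its VC dimension, and Blondal, Hatami, Hatami, Lalov and Tretiak ask the same for the $\mathbb{Z}_2$-index. Both problems are discussed by Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite[Section 4.3]{FHMNV}, who prove an upper bound that depends also on the number of columns. Since the sign complex contains $N(\CC)$, the following theorem answers all three questions in the negative.

\begin{thm}\label{thm:main}
There is an intersection-closed concept class $\CC$ on a countable set with
\[
\VC(\CC)=2\qquad\text{and}\qquad\sd(\CC)=\infty .
\]
In particular, for every $n$ there is a class $\CC_n$ on a finite set with $\VC(\CC_n)\le2$ and $\sd(\CC_n)\ge n$.
\end{thm}

The number $2$ cannot be lowered, see Proposition \ref{prp:tight}.

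One consequence concerns sample compression. A long-standing approach to the compression conjecture is to embed an arbitrary class in a maximum class, or more generally in an extremal class, without a large increase of the VC dimension \cite{FW,MW}. Chase, Chornomaz, Hanneke, Moran and Yehudayoff \cite{CCHMY} proved that an exponential increase can be necessary. Theorem \ref{thm:main} shows that the increase is not bounded by any function. Similar conclusions hold for list replicability and for disambiguation; the definitions are recalled in Section \ref{sec:classes}.

\begin{cor}\label{cor:main}
Let $n\ge1$, and let $\CC_n$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item Every extremal class that contains $\CC_n$ has VC dimension at least $n/2$.
\item If $\CC_n$ is $\ell$-list replicable, then $\ell\ge n/2+1$.
\item There are $\gamma=\gamma(n)<1$ and a class $\{H_u:u\in S^n\}$ on $S^n$, of VC dimension at most $2$, such that $x\in H_u$ whenever $\langle u,x\rangle\ge\gamma$ and $x\notin H_u$ whenever $\langle u,x\rangle\le-\gamma$.
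\end{enumerate}
\end{cor}

Part (1) appears to conflict with an embedding statement in \cite{RR}; see Remark \ref{rem:RR}.

Our method comes from the higher chordality of Adiprasito, Nevo and Samper \cite{ANS}. They call a chain a \emph{resolution} of a cycle if it bounds the cycle and uses no other vertices. They show that the existence of resolutions propagates from low degrees to high degrees, by resolving the link of a face in a cycle and using the result to remove that face. We run this argument in order complexes of lattices of breadth two, with one change: a resolution may use vertices that are newly adjoined to the lattice. The control over the old vertices is still what makes the induction work. The outcome is an acyclic complex with a free involution, in the spirit of the Kan--Thurston theorem \cite{KT,Leary}, and the bound on the breadth becomes the bound on the VC dimension.

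Section \ref{sec:notation} fixes notation, and Section \ref{sec:res} introduces extensions of lattices and resolutions in them. Section \ref{sec:operations} treats two operations that preserve breadth two. In Section \ref{sec:propagation} we prove that every cycle can be resolved, and we build the acyclic complex. Section \ref{sec:classes} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Basic notation}\label{sec:notation}

Lattices are finite unless we say otherwise. Their least and greatest elements $\bt$ and $\tp$ are distinct. The \Defn{proper part} of $L$ is $\ol L:=L\setminus\{\bt,\tp\}$. We regard a poset as a simplicial complex, whose \Defn{faces} are its finite totally ordered subsets, oriented in increasing order.

The word \Defn{chain} always means a simplicial chain with integer coefficients. Chain complexes are augmented: the empty face has degree $-1$, it is a cycle, and it is the boundary of every vertex. A complex is \Defn{acyclic} if every cycle is a boundary. We write $c^{(0)}$ for the set of vertices of the faces that occur in a chain $c$. If every vertex of a chain $r$ lies strictly above every vertex of a face $\sigma$, then concatenation defines a chain $\sigma*r$, and
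\begin{equation}\label{eq:join}
\partial(\sigma*r)=\partial\sigma*r+(-1)^{|\sigma|}\,\sigma*\partial r .
\end{equation}

A continuous map between spaces with involutions is \Defn{odd} if it commutes with the involutions. Spheres carry the antipodal involution. Infinite complexes have the weak topology, so every compact subset lies in a finite subcomplex.

\section{Extensions of lattices and resolution of cycles}\label{sec:res}

A triple $(a,b,c)$ of elements of a lattice is \Defn{independent} if
\[
a\wedge b\not\le c,\qquad a\wedge c\not\le b,\qquad b\wedge c\not\le a .
\]
A lattice without independent triples is said to have breadth at most two. For brevity we call it \Defn{narrow}.

A lattice $M$ is an \Defn{extension} of a lattice $L$ if $L$ is an induced subposet of $M$ with the same $\bt$ and $\tp$, and
\begin{enumerate}
\item[(E1)] every element of $M$ that lies below an element of $L\setminus\{\tp\}$ belongs to $L$;
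\item[(E2)] for every $m\in M$, the set $\{x\in L:x\le m\}$ has a greatest element $\pi(m)$.
\end{enumerate}
The following properties are immediate from the definitions.

\begin{fcts}\label{facts}
\mbox{}
\begin{enumerate}
\item Every interval of a narrow lattice is narrow.
\item The members of an independent triple are pairwise incomparable, and their pairwise meets differ from $\bt$. In particular, none of them is $\bt$, $\tp$ or an atom.
\item If $M$ is an extension of $L$, then $L$ is a sublattice of $M$: meets are preserved by {\rm(E1)} and joins by {\rm(E2)}. Moreover, $x\wedge m=x\wedge\pi(m)$ for all $x\in L\setminus\{\tp\}$ and $m\in M$.
\item An extension of an extension of $L$ is an extension of $L$.
\end{enumerate}
\end{fcts}

Let $z$ be a $k$-cycle of $\ol L$, and let $M$ be an extension of $L$. A \Defn{resolution of $z$ in $M$} is a $(k+1)$-chain $c$ of $\ol M$ such that
\[
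\partial c=z\qquad\text{and}\qquad c^{(0)}\cap L\subseteq z^{(0)}.
\]
For $M=L$ this is the notion of \cite{ANS}.

\section{Basic operations on narrow lattices}\label{sec:operations}

The first operation has the role that Dirac's gluing theorem has for chordal graphs, compare \cite[Section 4]{ANS}. We shall use two special cases of it. For $A=[g,\tp]$ it enlarges an upper interval, and for $g=\bt$ it amalgamates two extensions of one lattice.

\begin{lem}[Gluing Lemma]\label{lem:glue}
Let $P$ and $M$ be narrow lattices, and let $g\in P\setminus\{\tp\}$. Suppose that $M$ and the interval $[g,\tp]$ of $P$ are both extensions of a lattice $A=P\cap M$. Then $R=P\cup M$, with the order generated by those of $P$ and $M$, is a narrow extension of $P$, and it contains $M$ as an induced subposet.
\end{lem}

\begin{proof}
Let $\pi:M\to A$ be the map of (E2), and call the elements of $M\setminus A$ new. The order of $R$ can be described as follows. It restricts to the given orders on $P$ and on the set of new elements. For $p\in P$ and new $m$, we have $p<m$ exactly when $p\le\pi(m)$, and $m<p$ exactly when $p=\tp$. Indeed, this relation is a partial order because $\pi$ is monotone and $\pi(m)\neq\tp$ for new $m$, and by (E1) and (E2) it induces the given order on $M$.

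We compute meets in $R$. Two elements of $P$ have the same meet as in $P$. For new $m$ and $p\in P\setminus\{\tp\}$, all common lower bounds lie in $P$, so
\begin{equation}\label{eq:meet}
m\wedge p=\pi(m)\wedge p .
\end{equation}
Two new elements $m,m'$ have the same meet as in $M$. To see this, note that a common lower bound in $P$ is at most $\pi(m)\wedge\pi(m')$. This element lies in $A$ by Fact \ref{facts}(3), and hence below the meet of $m$ and $m'$ in $M$. Thus $R$ is a finite meet-semilattice with a greatest element, and so it is a lattice. By the description of the order, it is an extension of $P$.

Suppose that $R$ has an independent triple. As $P$ and $M$ are narrow, the triple has exactly one or two new members, and its other members lie in $\ol P$. If it is $(m,p,p')$ with only $m$ new, then \eqref{eq:meet} shows that $(\pi(m),p,p')$ is independent in $P$, which is impossible.

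So let the triple be $(m,m',p)$ with $m,m'$ new. By \eqref{eq:meet},
\[
\pi(m)\wedge p\not\le\pi(m')\qquad\text{and}\qquad\pi(m')\wedge p\not\le\pi(m).
\]
Since $P$ is narrow, it follows that $p\ge\pi(m)\wedge\pi(m')\ge g$. Hence there is a greatest element $a$ of $A$ below $p$. By \eqref{eq:meet} and Fact \ref{facts}(3),
\[
m\wedge p=\pi(m)\wedge p=\pi(m)\wedge a=m\wedge a,
\]
and likewise $m'\wedge p=m'\wedge a$. Also $m\wedge m'\not\le a$, because $a\le p$. Therefore $(m,m',a)$ is independent in $M$, a contradiction.
\end{proof}

The second operation is a substitute for the cone, which in general raises the breadth. It is a relative form of Danzer's construction $2^{\mathcal K}$ \cite{Danzer}. Closely related constructions are the reflection trick of Davis \cite{Davis} and the thickening of Osajda \cite{Osajda}.

\begin{lem}[Cube Lemma]\label{lem:cube}
Let $P$ be a narrow extension of $L$, and suppose that $Y=P\setminus L$ is nonempty. Then $L$ has a narrow extension $M$, containing $P$ as an induced subposet, such that every cycle of $Y$ of degree $k\ge0$ is the boundary of a chain of $M\setminus L$.
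\end{lem}

\begin{proof}
For $p\in P\setminus\{\tp\}$ put $D(p):=\{y\in Y:y\le p\}$. By (E1), $D(p)$ is nonempty exactly when $p\in Y$. We also have $D(p)\cap D(p')=D(p\wedge p')$.

For $y\in Y$ and $w\in\{0,1\}^Y$, the \Defn{cube of type $y$ through $w$} is
\[
Q(y,w):=\{v\in\{0,1\}^Y:\ v\text{ agrees with }w\text{ outside }D(y)\}.
\]
An inclusion $Q(y,w)\subseteq Q(y',w')$ forces $y\le y'$, so a cube determines its type. If two cubes of types $y,y'$ intersect, their intersection is a cube of type $y\wedge y'$ when $y\wedge y'\in Y$, and is a single point otherwise.

Let $M$ consist of the elements of $L$, all the cubes $Q(y,w)$, and all singletons $\{w\}$ with $w\neq0$. Order $L$ as before, and order the cubes and singletons by inclusion. Place all cubes and singletons strictly between $\bt$ and $\tp$. Finally, for $x\in\ol L$ and a cube $Q$ of type $y$, put
\[
x<Q\quad\Longleftrightarrow\quad 0\in Q\ \text{ and }\ x<y .
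\]
This defines a partial order. Identifying $y\in Y$ with $Q(y,0)$ makes $P$ an induced subposet, and $M\setminus P$ consists of the cubes and singletons that do not contain $0$.

We check that $M$ has meets. Two elements of $\ol P$ have the same meet as in $P$. Indeed, if they have a common lower bound $S\notin P$, then they are cubes $Q(y,0)$ and $Q(y',0)$ that share a nonzero point. Then $y\wedge y'\in Y$ and $S\subseteq Q(y\wedge y',0)$. Next let $S\in M\setminus P$. The only element of $L$ below $S$ is $\bt$, so $S\wedge x=\bt$ for $x\in\ol L$. If $S'$ is a cube or a singleton, then $S\cap S'$ is either empty or an element of $M$, and $S\wedge S'$ is $\bt$ or $S\cap S'$ accordingly.

Thus $M$ is a lattice. It satisfies (E1) over $L$ by construction. It satisfies (E2) with the old map $\pi$ on $P$ and with $\pi=\bt$ on $M\setminus P$.

Suppose that $M$ has an independent triple. It is not contained in $P$, and it contains no singleton, since singletons are atoms. It has no member in $L$ either, as such a member would have meet $\bt$ with the member outside $P$. So it consists of three cubes $Q_1,Q_2,Q_3$, of types $y_1,y_2,y_3$, and these intersect pairwise. Each cube is defined by prescribing some coordinates, and no two of the prescriptions conflict. Hence the three cubes have a common point.

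Since $P$ is narrow, we may assume that $y_1\wedge y_2\le y_3$. Then $D(y_1)\cap D(y_2)\subseteq D(y_3)$, and the common point gives $Q_1\cap Q_2\subseteq Q_3$. If $0\in Q_1\cap Q_2$, then all three cubes lie in $P$, which we have excluded. Otherwise $Q_1\wedge Q_2=Q_1\cap Q_2\le Q_3$, contrary to independence. So $M$ is narrow.

It remains to fill a cycle $z$ of $Y$ of degree $k\ge 0$. For each $w$, the map $\iota_w:y\mapsto Q(y,w)$ embeds the poset $Y$ in $M\setminus L$, and $\iota_0$ is the inclusion. Consider a face $\sigma=(y_0<\dots<y_k)$ of $Y$. Since $y_0\in D(y_i)$ for all $i$, changing the coordinate $y_0$ of $w$ does not change $\iota_w(\sigma)$. With $|w|$ the number of ones in $w$, it follows that
\[
\sum_{w\in\{0,1\}^Y}(-1)^{|w|}\,\iota_w(z)=0 .
\]
For $w\neq0$ the singleton $\{w\}$ lies below every vertex of the cycle $\iota_w(z)$. By \eqref{eq:join},
\[
z=\partial\Big(-\sum_{w\ne0}(-1)^{|w|}\,\{w\}*\iota_w(z)\Big).\qedhere
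\]
\end{proof}

\section{Propagation of resolutions}\label{sec:propagation}

The Cube Lemma fills a cycle once it has been moved off $L$. To move it, we use the replacement step from the proof of the propagation theorem \cite[Theorem 5.1]{ANS}.

\begin{thm}[Propagation]\label{thm:prop}
Let $L$ be a narrow lattice, and let $k\ge-1$. Every $k$-cycle of $\ol L$ has a resolution in some narrow extension of $L$.
\end{thm}

\begin{proof}
We use induction on $k$, for all narrow lattices at once. For $k=-1$, adjoin to $L$ one element $m$ that is comparable only to $\bt$ and $\tp$. This gives an extension, which is narrow because $m$ is an atom. Every $(-1)$-cycle is resolved by a multiple of the vertex $m$.

Let $z$ be a $k$-cycle of $\ol L$ with $k\ge0$. We consider triples $(P,z',c)$ in which $P$ is a narrow extension of $L$, and $z'$ and $c$ are chains of $\ol P$ with
\begin{equation}\label{eq:state}
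z=z'+\partial c\qquad\text{and}\qquad\big(z'^{(0)}\cup c^{(0)}\big)\cap L\subseteq z^{(0)} .
\end{equation}
One such triple is $(L,z,0)$. By (E1), in every face of $\ol P$ the vertices in $L$ precede the others. So we can write uniquely
\[
z'=\sum_\sigma\sigma*z'_\sigma ,
\]
where $\sigma$ runs through the faces of $\ol L$, including the empty face, and $z'_\sigma$ is a chain of $P\setminus L$ whose vertices lie above those of $\sigma$.

Suppose that $z'$ has a vertex in $L$. Let $s\ge1$ be the largest cardinality of a face $\sigma$ with $z'_\sigma\ne0$, and let $t$ be the number of such faces of cardinality $s$. Choose one of them, call it $\sigma$, and let $g$ be its greatest element. By the maximality of $s$, the faces that meet $L$ exactly in $\sigma$ contribute $(-1)^s\sigma*\partial z'_\sigma$ to $\partial z'=0$. Hence $z'_\sigma$ is a cycle. It has degree $k-s<k$, and it lies in the proper part of the narrow lattice $[g,\tp]\subseteq P$.

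By induction, $z'_\sigma$ has a resolution $r$ in a narrow extension $M$ of $[g,\tp]$, and we may assume that $M\cap P=[g,\tp]$. By the Gluing Lemma, $P\cup M$ is a narrow extension of $P$, and so of $L$. Every vertex of $r$ lies strictly above $g$, and it is either a vertex of $z'_\sigma$ or an element of $M\setminus P$. In particular, $r$ has no vertex in $L$.

Replace $P$ by $P\cup M$, replace $c$ by $c+(-1)^s\sigma*r$, and replace $z'$ by
\[
z'-(-1)^s\partial(\sigma*r)=z'-\sigma*z'_\sigma-(-1)^s\,\partial\sigma*r .
\]
Condition \eqref{eq:state} is preserved. The summand of $z'$ indexed by $\sigma$ disappears, and since $r$ has no vertex in $L$, the only other summands that change are indexed by proper faces of $\sigma$. So either the new cycle has no vertex in $L$, or the pair $(s,t)$ has decreased lexicographically.

After finitely many steps we reach a triple $(P,z',c)$ in which $z'$ is a cycle of $P\setminus L$. If $z'=0$, then $c$ resolves $z$. Otherwise the Cube Lemma gives a narrow extension of $L$ that contains $P$, and in it a chain $c'$ with $\partial c'=z'$ and with no vertex in $L$. Then $c+c'$ resolves $z$.
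\end{proof}

Resolutions can be adjoined symmetrically. Call a lattice \Defn{antipodal} if it is equipped with an order-preserving involution $\tau$ such that
\[
x\vee\tau x=\tp\qquad\text{for all }x\neq\bt .
\]

\begin{prp}\label{prp:acyclic}
There is a countable narrow antipodal lattice $L_\infty$ whose proper part is acyclic and has at least six elements.
\end{prp}

\begin{proof}
Let $L$ be a finite narrow antipodal lattice, and let $z$ be a cycle of $\ol L$. By Theorem \ref{thm:prop}, $z$ bounds in a narrow extension $M$ of $L$. Take a second extension $M'$ of $L$, with $M\cap M'=L$, together with an isomorphism $\varphi:M\to M'$ that restricts to $\tau$ on $L$. By the Gluing Lemma with $g=\bt$, the union $R=M\cup M'$ is a narrow extension of $M$, and hence of $L$.

The maps $\varphi$ and $\varphi^{-1}$ agree on $L$, and together they form an order-preserving involution of $R$ that extends $\tau$. For $x\in L\setminus\{\bt\}$ we still have $x\vee\tau x=\tp$, by Fact \ref{facts}(3). For $m\in M\setminus L$, the upper bounds of $m$ other than $\tp$ lie in $M\setminus L$, while those of $\varphi(m)$ lie in $M'\setminus L$. So $m\vee\varphi(m)=\tp$, and $R$ is antipodal.

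Let $L_0$ be the lattice whose proper part is an antichain of six elements, interchanged in pairs by $\tau$. It is narrow and antipodal. Given $L_j$, apply the step above successively to finitely many cycles that generate the reduced homology of $\ol{L_j}$ in all degrees. This gives a narrow antipodal extension $L_{j+1}$ in which every cycle of $\ol{L_j}$ bounds.

Each $L_j$ is a sublattice of the next, so $L_\infty:=\bigcup_jL_j$ is an antipodal lattice. Any triple and any cycle lie in some $L_j$. Hence $L_\infty$ is narrow, and its proper part is acyclic.
\end{proof}

\section{Concept classes: spheres, embeddings and replicability}\label{sec:classes}

\subsection{The class}

Let $K$ be the proper part of $L_\infty$, viewed as a simplicial complex. The involution $\tau$ fixes no vertex of $K$. Choose a set $E$ that contains exactly one vertex from each orbit, so that $|E|\ge3$, and put
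\[
C_g:=\{e\in E:e\le g\}\qquad\text{for }g\in L_\infty\setminus\{\tp\}.
\]
These concepts will give a copy of $K$ in $N(\CC)$. We add a few more in order to make $N(\CC)$ simply connected. Let $X$ consist of $E$ and of new points $p$ and $p_e$, $e\in E$. Let $T$ be the tree on $X$ with the edges $\{p,p_e\}$ and $\{p_e,e\}$ for $e\in E$. We define $\CC$ to consist of
\begin{center}
the sets $C_g$, the singletons of $X$, the edges of $T$, and $X$ itself.
\end{center}
Since $C_{\bt}=\emptyset$ and $C_g\cap C_h=C_{g\wedge h}$, this class is intersection-closed.

\begin{lem}\label{lem:vc}
There are no points $x_1,x_2,x_3\in X$ and concepts $B_1,B_2,B_3\in\CC$ such that $x_j\in B_i$ exactly when $i\ne j$. Consequently $\VC(\CC)=2$.
\end{lem}

\begin{proof}
Suppose that there are such points and concepts. Each $B_i$ has at least two elements and differs from $X$, so it is an edge of $T$ or a set $C_g$.

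If all three points lie in $E$, then $B_i=C_{g_i}$ for suitable $g_i$, because no edge of $T$ is contained in $E$. Now $x_3\le g_1\wedge g_2$ and $x_3\not\le g_3$, and similarly for the other indices. So $(g_1,g_2,g_3)$ is independent, which is impossible.

Otherwise, say $x_1\notin E$. Then $B_2$ and $B_3$ are edges, so $x_2$ and $x_3$ are neighbors of $x_1$ in $T$. At most one neighbor of $x_1$ lies in $E$, and so $B_1$ is an edge too. This gives a triangle in a tree.

Hence no three points are shattered. An edge of $T$ is shattered, so $\VC(\CC)=2$.
\end{proof}

The excluded configuration is symmetric in points and concepts, so the dual VC dimension of $\CC$ is at most two as well.

\begin{lem}\label{lem:sc}
The complex $N(\CC)$ is simply connected, and there is an odd map $K\to N(\CC)$.
\end{lem}

\begin{proof}
For $e\in E$, send the vertex $e$ of $K$ to $(e,+)$ and the vertex $\tau e$ to $(e,-)$. Let $\sigma$ be a face of $K$ with greatest element $g$. If $e\in\sigma$, then $e\in C_g$. If $\tau e\in\sigma$, then $e\notin C_g$, because $e\vee\tau e=\tp\neq g$. So $C_g$ realizes the image of $\sigma$. The negative of this image is the image of the face $\tau\sigma$, and it is therefore realized too. We obtain an odd simplicial map $K\to N(\CC)$.

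Since $X$ and $\emptyset$ are concepts, $N(\CC)$ contains the full simplices on $X\times\{+\}$ and on $X\times\{-\}$. Collapsing each of these two disjoint contractible subcomplexes to a point does not change the homotopy type. The resulting CW complex has two vertices. Since singletons are concepts, it has one edge $[x,y]$, coming from $\{(x,+),(y,-)\}$, for every ordered pair of distinct points of $X$.

Let $\{x,x'\}$ be an edge of $T$, and let $y\notin\{x,x'\}$. The concepts $\{x,x'\}$ and $\{y\}$ show that the triangle $\{(x,+),(x',+),(y,-)\}$ and its negative lie in $N(\CC)$. These triangles give homotopies $[x,y]\simeq[x',y]$ and $[y,x]\simeq[y,x']$ relative to the endpoints.

Think of $(x,y)$ as the position of two labeled tokens on $T$. We have shown that sliding a token to an unoccupied neighbor preserves the homotopy class of $[x,y]$. The tree $T$ is a subdivided star with at least three legs. From any position the tokens can be moved to two different leaves, and after that either token can be moved to any unoccupied leaf. So any position can be reached from any other. All edges $[x,y]$ are therefore homotopic relative to their endpoints, and the complex is simply connected.
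\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:vc}, it remains to find the spheres. Write $N=N(\CC)$. As $N$ is simply connected, a map $K\to N$ extends over the cone $CK$ provided that the groups
\[
H^{i+1}(CK,K;\pi_iN)\cong\widetilde H^{i}(K;\pi_iN)
\]
vanish for all $i$, see \cite[Corollary 4.73]{Hatcher}. They do vanish, by the universal coefficient theorem, because $K$ is acyclic. Extend the map of Lemma \ref{lem:sc} over one of the two cones of the suspension $K*S^0$, and over the other by symmetry. This gives an odd map $K*S^0\to N$, where the involution of $K*S^0$ acts by $\tau$ on $K$ and interchanges the two poles.

The suspension of an acyclic complex is simply connected and acyclic, and hence it is contractible. So an odd map $S^{n-1}\to K*S^0$ extends over the upper hemisphere of $S^n$, and then by symmetry to an odd map on $S^n$. Starting from $S^0$, we obtain odd maps $S^n\to K*S^0\to N$ for all $n$.

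The image of $S^n$ lies in a finite subcomplex of $N$, which involves only a finite set $X_n\subseteq X$. The class $\CC_n:=\{C\cap X_n:C\in\CC\}$ then satisfies $\VC(\CC_n)\le2$ and $\sd(\CC_n)\ge n$.
\end{proof}

No such example exists in VC dimension one. This is known, compare \cite{CMW}, and we include a short argument.

\begin{prp}\label{prp:tight}
If $\VC(\mathcal D)\le1$, then $\sd(\mathcal D)\le2$.
\end{prp}

\begin{proof}
By compactness we may assume that the domain is finite. Alon, Moran and Yehudayoff \cite{AMY} proved that a finite class of VC dimension at most one has sign rank at most three. That is, there are vectors $a_x\in\RR^3$ such that for every concept $C$ some linear functional is positive on $a_x$ for $x\in C$ and negative on $a_x$ for $x\notin C$. The map $(x,\pm)\mapsto\pm a_x$, extended linearly over faces, is then an odd map $N(\mathcal D)\to\RR^3\setminus\{0\}$. The Borsuk--Ulam theorem gives the claim.
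\end{proof}

\subsection{Consequences}

The passage from spheres to the three parts of Corollary \ref{cor:main} follows the ideas of \cite{CCMY,CCHMY,CMW}; we give the arguments in full. Fix an odd map $f:S^n\to N(\CC_n)$. A finite $D$-dimensional polyhedron embeds in $\RR^{2D+1}$, so the Borsuk--Ulam theorem has the following consequence:
\begin{enumerate}
\item[$(*)$] \emph{If a continuous map from $S^n$ to a finite polyhedron of dimension at most $D$ identifies no two antipodal points, then $n\le2D$.}
\end{enumerate}

\subsubsection*{Extremal classes}
A class $\EE$ on a finite set $Z$ is \Defn{extremal}, also called ample or lopsided, if it shatters exactly $|\EE|$ sets. Maximum classes are extremal. The \Defn{cube complex} $Q(\EE)$ is the union of the faces of $[0,1]^Z$ all of whose vertices are indicator vectors of concepts. Its dimension is at most $\VC(\EE)$.

We use two standard facts. First, the traces of an extremal class on a subset of $Z$ form an extremal class, and so do the concepts that realize a given sample \cite{BCDK}. Second, the cube complex of a nonempty extremal class is contractible, and even collapsible \cite{CCMW}.

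\begin{proof}[Proof of Corollary \ref{cor:main}(1)]
Let $\EE\supseteq\CC_n$ be extremal. If $\EE$ is defined on a larger domain, replace it by its traces on $X_n$. For a nonempty face $\sigma$ of $N(\CC_n)$, let $Q_\sigma\subseteq Q(\EE)$ be the cube complex of the concepts of $\EE$ that realize $\sigma$. It is nonempty and contractible. Moreover, $Q_{\sigma'}\subseteq Q_\sigma$ for $\sigma\subseteq\sigma'$, and $Q_\sigma\cap Q_{-\sigma}=\emptyset$.

By induction over the skeleta of the barycentric subdivision, there is a continuous map $h:N(\CC_n)\to Q(\EE)$ that sends each simplex $\sigma_0\subset\dots\subset\sigma_j$ into $Q_{\sigma_0}$. The opposite simplex is sent into $Q_{-\sigma_0}$, so $h\circ f$ identifies no antipodal points. Now $(*)$ gives $n\le2\VC(\EE)$.
\end{proof}

\begin{rem}\label{rem:RR}
The classes $\CC_n$ are intersection-closed. As we understand it, \cite{RR} asserts that every intersection-closed class of VC dimension $d$ is contained in an extremal class of VC dimension at most $11d$. Corollary \ref{cor:main}(1) contradicts that assertion. We have not traced the discrepancy to a particular step of \cite{RR}, and we use nothing from that paper. The existence of small compression schemes for intersection-closed classes is not affected, since one can compress a sample to a minimal subset of its positive points with the same closure.
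\end{rem}

\subsubsection*{List replicability}
A probability distribution on $X_n\times\{+,-\}$ is realizable if some concept realizes its support. The \Defn{error} of a hypothesis $H\subseteq X_n$ is the probability of drawing a labeled point that $H$ does not realize.

We call $\CC_n$ \Defn{$\ell$-list replicable} if for every $\delta>0$ there is a randomized rule, which receives a fixed number of independent examples and outputs a hypothesis, with the following property. For every realizable distribution there is a list of at most $\ell$ hypotheses, each of error at most $1/3$, that contains the output with probability at least $1-\delta$. The usual definition \cite{CMY} requires this for arbitrarily small error, so our lower bound applies to it too.

\begin{proof}[Proof of Corollary \ref{cor:main}(2)]
Through barycentric coordinates, each point $f(x)$ is a realizable distribution. Fix a rule for some $\delta<1/(\ell+1)$. For a hypothesis $H$, let $U_H$ be the set of $x\in S^n$ such that the rule, given examples from $f(x)$, outputs $H$ with probability greater than $\delta$. This probability is continuous in $x$, so $U_H$ is open. The sets $U_H$ cover $S^n$, since $(1-\delta)/\ell>\delta$.

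If $x\in U_H$, then $H$ is on the list for $f(x)$. Hence no point lies in more than $\ell$ of the sets. Also, no $U_H$ contains two antipodal points, because the errors of $H$ for $f(x)$ and $f(-x)$ add up to $1$. A partition of unity therefore maps $S^n$ to the nerve of the cover, which has dimension at most $\ell-1$, without identifying antipodal points. By $(*)$ we have $n\le2\ell-2$.
\end{proof}

\subsubsection*{Halfspaces with margin}
Finally, we pull the class $\CC_n$ back to the sphere.

\begin{proof}[Proof of Corollary \ref{cor:main}(3)]
Put $\eta=1/(2|X_n|)$. For $x\in S^n$, choose a vertex $v(x)$ of $N(\CC_n)$ at which $f(x)$ has barycentric coordinate at least $\eta$. For $u\in S^n$, choose a concept $B_u\in\CC_n$ that realizes the support of $f(u)$, and put
\[
H_u:=\{x\in S^n:\ B_u\text{ realizes }\{v(x)\}\}.
\]
By uniform continuity there is $\gamma<1$ such that corresponding coordinates of $f(u)$ and $f(x)$ differ by less than $\eta$ whenever $\langle u,x\rangle\ge\gamma$. In that case $v(x)$ lies in the support of $f(u)$, so $x\in H_u$. If $\langle u,x\rangle\le-\gamma$, then $v(x)$ lies in the support of $f(-u)=-f(u)$, so $x\notin H_u$.

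Suppose that the sets $H_u$ shatter three points $x_1,x_2,x_3$. The points of $X_n$ that underlie $v(x_1),v(x_2),v(x_3)$ are then distinct and shattered by $\CC_n$, which is impossible.
\end{proof}

Our construction gives no control of $\gamma$ as $n$ grows. It therefore leaves open the form of the disambiguation problem of \cite{AHHM} in which the margin is fixed.

\begin{problem}
Are there $\gamma<1$ and $d$, both independent of $n$, such that Corollary \ref{cor:main}(3) holds for all $n$ with margin $\gamma$ and VC dimension at most $d$?
\end{problem}

\end{document}
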